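\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}

\title[Polynomials in randomly permuted matrices]{Strong asymptotic freeness and outlying eigenvalues for polynomials in randomly permuted matrices}
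\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study polynomials in several families of deterministic $N\times N$ matrices, each conjugated by its own uniformly random permutation matrix, with or without random signs. The matrices may be sparse or dense. We assume that each family converges in norm, and that polynomials in the family have almost constant diagonals outside $N^{o(1)}$ coordinates. In the absence of spikes, we prove that the families are strongly asymptotically free in probability. When there are spikes, we determine the outliers, their multiplicities and their eigenvector overlaps, and these agree with those of the unitarily invariant model. The result contains the theorems of Collins--Male and Bordenave--Collins, for convergence in probability. It produces strongly convergent permutation representations of free products from those of the factors. It also shows that a randomly signed and permuted Fourier matrix can replace a Haar unitary. The proof reveals the permutations one coordinate at a time and controls the fourth moment of a Schur complement.
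\end{abstract}

\maketitle

\section{Introduction}

Consider selfadjoint $N\times N$ matrices $A_N$ and $B_N$ whose eigenvalue distributions tend to compactly supported measures $\mu$ and $\nu$, a random unitary matrix $U_N$, and a selfadjoint polynomial $P$ in two noncommuting variables. Let $a$ and $b$ be free with distributions $\mu$ and $\nu$. Free probability makes three predictions about $P(A_N,U_NB_NU_N^*)$:
\begin{enumerate}
\item[(a)] its eigenvalue distribution tends to the distribution of $P(a,b)$;
\item[(b)] if $A_N$ and $B_N$ have no \emph{spikes}, that is, no eigenvalues staying away from $\supp\mu$ and $\supp\nu$, then it has no eigenvalues staying away from the spectrum of $P(a,b)$;
\item[(c)] spikes may create such eigenvalues, called \emph{outliers}, whose positions and eigenvector overlaps depend only on $P,\mu,\nu$ and the spikes.
\end{enumerate}
For Haar distributed $U_N$, statement (a) is due to Voiculescu \cite{V91}, and (b), known as strong asymptotic freeness, to Collins and Male \cite{CM}. Statement (c) was proved by Belinschi, Bercovici and Capitaine \cite{BBC}, for spikes in one of the matrices. There are parallel results for Gaussian and Wigner matrices \cite{HT,M,BC,BBC}.

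We prove all three statements when $U_N$ is only a \emph{random permutation matrix}, with or without signs. Without signs, we work on the orthogonal complement of the constant vector. Some condition on the eigenvectors is needed, because diagonal matrices still commute after being permuted. We require that polynomials in $A_N$ and polynomials in $B_N$ have almost constant diagonals, apart from $N^{o(1)}$ entries. This covers circulant matrices, adjacency matrices of vertex-transitive graphs, and typical unitary conjugates of arbitrary matrices. Any number of families of matrices is allowed, and each family may have spikes.

The precise statements are Theorems \ref{main} and \ref{outliers}. They have two notable consequences.
\begin{itemize}
\item Given strongly convergent permutation representations of several groups, with few fixed points, a random relabeling gives a strongly convergent permutation representation of their free product. For example, a discrete torus with an added random perfect matching has no nontrivial outlying eigenvalues.
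\item A Fourier matrix multiplied by random signs and a random permutation makes \emph{arbitrary} strongly convergent families strongly asymptotically free.
\end{itemize}

For permutations, statement (a) goes back to Nica \cite{Ni}, and is understood in great generality through freeness over the diagonal \cite{ACDGM}. For randomized Fourier matrices it is due to Anderson and Farrell \cite{AF}. Statement (b) is much more delicate. Friedman's theorem \cite{F} on random regular graphs is a special case. Bordenave and Collins \cite{BoC} proved it for independent uniform permutations, and a second proof is in \cite{CGTV}. The method of \cite{CGTV} was extended to surface groups in \cite{MPH}; see \cite{Mag} for a survey. These theorems do not include deterministic matrices. A bound on the second eigenvalue of a permuted sparse bistochastic matrix is given in \cite{BQZ}. To our knowledge, (b) and (c) were not known for general permuted families.

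Our proof uses neither moments of growing order nor an expansion in $1/N$, and it does not rely on any earlier strong convergence theorem. The reduction to a linear problem is Pisier's \cite{Pi}. The subordination identities are those behind Lehner's norm formulas \cite{Le}, and they play the role of the nonbacktracking operator in \cite{BoC}. The description of spikes by induced representations is a form of the type B and conditionally free descriptions in \cite{Sh,CDG}. Following a resolvent along an incremental construction is an idea familiar from \cite{BSS,SW}. The new ingredients are the inequality of Proposition \ref{key} and the process used to prove it.

\section{Notation and preliminaries on free products}\label{prelim}

We write $\|B\|$ for the operator norm, $|B|$ for the Hilbert--Schmidt norm, $\tr$ for the normalized trace, and $B_+$ for the positive part of a selfadjoint matrix. The inequality $B<B'$ means that $B'-B$ is positive and invertible. Linear maps are applied entrywise to matrices, and tensor products with identities are often omitted.

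Fix $d\ge2$ and unital $C^*$-algebras $\cA_1,\dots,\cA_d$ with tracial states $\tau_j$. \emph{The traces need not be faithful}; this is how spikes enter. Let $\lambda_j$ be the GNS representation of $\tau_j$. Its kernel is the ideal $\cI_j=\{b:\tau_j(b^*b)=0\}$. A \emph{reduced word} is a nonempty product of letters of trace zero in which consecutive letters come from different algebras.

The free product representation $\lambda$ acts on a space
$$\cH=\C\Omega\oplus\cE_1\oplus\dots\oplus\cE_d,$$
where $\cE_i$ is the closed span of the vectors $\lambda(w)\Omega$ with $w$ a reduced word ending in $\cA_i$; see \cite{VDN}. The algebra $\lambda(\cA_i)$ leaves invariant $\C\Omega\oplus\cE_i$ and each $\cE_j$ with $j\ne i$.

Put $\cH^{(j)}=\cH\ominus\cE_j$, and let $p_\Omega$ be the projection onto $\C\Omega$. A unital representation $\pi$ of $\cA_j$ on $\cK$ induces a representation $\Ind\pi$ of all the algebras on $\cH^{(j)}\otimes\cK$:
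$$
\Ind\pi(b)=\begin{cases}\lambda(b)\otimes1,& b\in\cA_i,\ i\ne j,\\
\lambda(b)(1-p_\Omega)\otimes1+p_\Omega\otimes\pi(b),& b\in\cA_j.\end{cases}
$$
Concatenation of words identifies $\Ind\lambda_j$ with $\lambda$.

Choose a representation $\pi_j^0$ of $\cA_j$ on a space $\cK_j^0$ whose restriction to $\cI_j$ is faithful and nondegenerate, with $\cK_j^0=0$ if $\cI_j=0$. Then $\pi_j=\lambda_j\oplus\pi_j^0$ is faithful. We denote by $\cC$ the $C^*$-algebra generated by $\cA_1,\dots,\cA_d$ in the representation $\bigoplus_j\Ind\pi_j$, and we set $\tau(y)=\langle\lambda(y)\Omega,\Omega\rangle$. If all the traces are faithful, $(\cC,\tau)$ is the usual reduced free product.

\begin{lemma}\label{compress}
For $y\in\cC$, the compression of $\Ind\pi_j(y)$ to the copy of the space of $\pi_j$ over $\Omega$ equals $\pi_j(\Phi_j(y))$ for a unique $\Phi_j(y)\in\cA_j$. The map $\Phi_j$ vanishes on all reduced words except the single letters from $\cA_j$, and
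$$byb'=b\,\Phi_j(y)\,b',\qquad b,b'\in\cI_j,\ y\in\cC.$$
Moreover, $\Omega\otimes\cK$ is cyclic for every induced representation $\Ind\pi$.
\end{lemma}

\begin{proof}
A reduced word $w$ that ends outside $\cA_j$ maps $\Omega\otimes\xi$ to $\lambda(w)\Omega\otimes\xi$, which is orthogonal to $\Omega\otimes\cK$. This proves cyclicity. Since $\cA_j$ commutes with $p_\Omega\otimes1$, it also shows that every reduced word outside $\cA_j$ has compression zero. The reduced words and $1$ span a dense subspace of $\cC$, so $\Phi_j$ is well defined. Finally, $b\in\cI_j$ acts as $p_\Omega\otimes\pi_j(b)$ in $\Ind\pi_j$, and as zero in $\Ind\pi_i$ for $i\ne j$.
\end{proof}

\section{Description of the models}\label{models}

We treat two models at the same time. To a set $I$ of $m\ge3$ \emph{sites} we attach a Hilbert space $V(I)$ and unit vectors $e_x\in V(I)$, $x\in I$.
\begin{itemize}
\item In the \emph{signed model}, $V(I)=\C^I$ and $e_x=1_{\{x\}}$. We put $\kappa=0$.
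\item In the \emph{unsigned model}, $V(I)=\{f\in\C^I:\sum_xf(x)=0\}$ and
$$e_x=\sqrt{\tfrac m{m-1}}\,\bigl(1_{\{x\}}-\tfrac1m1_I\bigr).$$
We put $\kappa=1/(m-1)$, and we note that $\sum_xe_x=0$.
\end{itemize}
In both cases $\langle e_x,e_z\rangle=-\kappa$ for $x\ne z$, and
\begin{equation}\label{frame}
\sum_{x\in I}e_xe_x^*=(1+\kappa)1_{V(I)},\qquad V(I)=V(I\setminus\{x\})\oplus\C e_x .
\end{equation}
The vector attached to $z$ in the smaller set $I\setminus\{x\}$ is
\begin{equation}\label{newframe}
e_z'=(1-\kappa^2)^{-1/2}(e_z+\kappa e_x).
\end{equation}
We also regard $e_x$ as an isometry $\C^n\to\C^n\otimes V(I)$, and write $B_{xz}=e_x^*Be_z\in M_n(\C)$ for an operator $B$ on $\C^n\otimes V(I)$.

Let $V_m=V(\{1,\dots,m\})$. Let $\Pi_1,\dots,\Pi_d$ be independent and uniformly distributed among the $N\times N$ signed permutation matrices in the first model, and among the permutation matrices in the second. They act on $V_N$. The size $N$ tends to infinity through any infinite set of integers.

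For each $j$, let $\mathbf A_N^{(j)}$ be a deterministic finite tuple of operators on $V_N$, and let $\mathbf a^{(j)}$ be a tuple of the same length that generates $\cA_j$. We assume that, for every $j$ and every $*$-polynomial $Q$,
\begin{itemize}
\item[(A1)] $\|Q(\mathbf A_N^{(j)})\|\to\|Q(\mathbf a^{(j)})\|$;
\item[(A2)] for every $\varepsilon>0$, at most $N^{o(1)}$ sites $x$ satisfy
$$\bigl|Q(\mathbf A_N^{(j)})_{xx}-\tau_j(Q(\mathbf a^{(j)}))\bigr|>\varepsilon .$$
\end{itemize}
For a $*$-polynomial $P$ in all the variables, the matrix under study is
$$P_N=P\bigl(\Pi_1\mathbf A_N^{(1)}\Pi_1^*,\dots,\Pi_d\mathbf A_N^{(d)}\Pi_d^*\bigr).$$
The corresponding element of $\cC$ is denoted $P(\mathbf a)$.

\begin{rem}\label{random}
Our results also apply to random tuples independent of the $\Pi_j$, provided that (A1) holds in probability and that the number of sites in (A2) has bounded expectation. Indeed, every subsequence then has a further subsequence along which (A1) and (A2) hold almost surely for all rational $Q$ and $\varepsilon$, hence for all $Q$ and $\varepsilon$. One then conditions on the tuples.
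\end{rem}

\section{Linearization}

The following argument of Pisier \cite{Pi} reduces the problem to the top of the spectrum of a sum.

\begin{lemma}\label{linear}
Let $\Psi_j:\cA_j\to\cQ$ be unital $*$-homomorphisms into a $C^*$-algebra. Suppose that, for every $n$ and all selfadjoint $X_j\in M_n(\cA_j)$, the inequality $\sum_jX_j\le0$ in $M_n(\cC)$ implies $\sum_j\Psi_j(X_j)\le0$. Then the $\Psi_j$ have a common extension to a $*$-homomorphism $\Psi:\cC\to\cQ$.
\end{lemma}

\begin{proof}
By hypothesis, $\sum b_j\mapsto\sum\Psi_j(b_j)$ is well defined, unital and completely positive on the operator system $\cA_1+\dots+\cA_d\subset\cC$. Represent $\cQ$ faithfully on a Hilbert space, and extend the map to $\cC$ by Arveson's theorem. The extension is multiplicative on each $\cA_j$, so its multiplicative domain contains every $\cA_j$ and is therefore all of $\cC$. See \cite{Pa} for these two facts about completely positive maps.
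\end{proof}

\section{Subordination}

We need the matrix-valued subordination functions \cite{V00} only at one real point to the right of the spectrum, together with their derivatives there. We derive the required identities directly, because our traces may not be faithful.

\begin{lemma}\label{subord}
Let $X_j\in M_n(\cA_j)$ be selfadjoint, and suppose that $H=\sum_jX_j<0$ in $M_n(\cC)$. There are selfadjoint $\omega_j\in M_n(\C)$ and positive definite $G,Z_j\in M_n(\C)$ such that $\omega_j>X_j$ in $M_n(\cA_j)$, and the elements
$$S_j=G^{-1/2}(\omega_j-X_j)^{-1}G^{-1/2}-1$$
satisfy
$$\sum_j\omega_j=(d-1)G^{-1},\qquad \tau_j(S_j)=0,\qquad Z_j=G+\sum_{i\ne j}\tau_i(S_iZ_iS_i).$$
\end{lemma}

\begin{proof}
Let $t$ be real and so close to $0$ that $H<t$. The compression of $\lambda(H)$ to $\C^n\otimes\bigoplus_i\cE_i$ is block diagonal, with blocks $H_i$. Let $u_i$ be the block of $\lambda(H)$ from $\C^n\otimes\Omega$ to $\C^n\otimes\cE_i$, and set
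$$s_i(t)=\tau_i(X_i)+u_i^*(t-H_i)^{-1}u_i,\qquad\omega_j(t)=t-\sum_{i\ne j}s_i(t).$$
The Schur complement formula shows that $G(t)=\tau((t-H)^{-1})$ satisfies $G^{-1}=t-\sum_is_i$. Hence $\sum_j\omega_j=t+(d-1)G^{-1}$.

In the representation $\Ind\pi_j$, the Schur complement of $t-H$ onto the subspace over $\Omega$ is $\omega_j(t)-\pi_j(X_j)$. Thus $\omega_j(t)>X_j$. Looking at the summand $\Ind\lambda_j\cong\lambda$, we find that $g_j=(\omega_j-X_j)^{-1}$ satisfies $\tau_j(g_j)=G$.

Now differentiate in $t$. We have $s_i'\le0$, so $\omega_j'=1-\sum_{i\ne j}s_i'\ge1$. From $G^{-1}=\omega_j-s_j$ and $G'=-\tau_j(g_j\omega_j'g_j)$ we obtain
$$-s_j'=G^{-1}\tau_j(g_j\omega_j'g_j)G^{-1}-\omega_j'=G^{-1}\tau_j\bigl((g_j-G)\omega_j'(g_j-G)\bigr)G^{-1}.$$
Take $t=0$ and $Z_j=G^{1/2}\omega_j'G^{1/2}$. The last identity reads $\tau_j(S_jZ_jS_j)=-G^{1/2}s_j'G^{1/2}$, and the lemma follows.
\end{proof}

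\section{Main results and examples}

\begin{thm}\label{main}
Assume {\rm(A1)} and {\rm(A2)}, in either the signed or the unsigned model. For every $*$-polynomial $P$,
$$\tr P_N\to\tau(P(\mathbf a))\quad\text{and}\quad\|P_N\|\to\|P(\mathbf a)\|_\cC\quad\text{in probability.}$$
In particular, if the traces $\tau_j$ are faithful, the tuples $\Pi_j\mathbf A^{(j)}_N\Pi_j^*$ are strongly asymptotically free in probability.
\end{thm}

Suppose next that each tuple consists of one selfadjoint matrix $A_N^{(j)}$, which satisfies (A2) with $\tau_j$ given by a compactly supported measure $\mu_j$. Let $\Theta_j\subset\mathbb R\setminus\supp\mu_j$ be a finite set of spikes. Assume that each $\theta\in\Theta_j$ is an eigenvalue of $A_N^{(j)}$ of fixed multiplicity $k_{j,\theta}\ge1$, and that the largest distance from the other eigenvalues to $\supp\mu_j$ tends to zero. Then (A1) holds with $\cA_j=C(\supp\mu_j\cup\Theta_j)$.

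Denote by $a$ the $d$-tuple of generators in the representation $\lambda$. It is a free tuple with distributions $\mu_j$. Denote by $a^{j,\theta}$ the same tuple in the representation on $\cH^{(j)}$ induced by evaluation at $\theta$.

\begin{thm}\label{outliers}
In this situation, let $P$ be selfadjoint.

{\rm(1)} The spectrum of $P_N$ converges in probability, in the Hausdorff metric, to
$$\sigma(P(a))\cup\bigcup_j\bigcup_{\theta\in\Theta_j}\sigma(P(a^{j,\theta})).$$

{\rm(2)} Let $t\in\mathbb R\setminus\sigma(P(a))$. The projection $f_{j,\theta}$ onto $\ker(t-P(a^{j,\theta}))$ has finite rank. For every sufficiently small $\varepsilon>0$, with probability tending to one, $P_N$ has exactly
$$\sum_j\sum_{\theta\in\Theta_j}k_{j,\theta}\rank f_{j,\theta}$$
eigenvalues in $(t-\varepsilon,t+\varepsilon)$, counted with multiplicity.

{\rm(3)} Let $f_N$ be the spectral projection of $P_N$ for this interval, and let $q_N$ be the spectral projection of $\Pi_jA_N^{(j)}\Pi_j^*$ for $\theta\in\Theta_j$. Then
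$$\bigl\|q_Nf_Nq_N-\|f_{j,\theta}\Omega\|^2q_N\bigr\|\to0\quad\text{in probability.}$$
\end{thm}

The limits depend only on $P$, the measures and the spikes. By the next corollary, they are also the limits in the unitarily invariant model. For two matrices with spikes in one of them, they are therefore given by the subordination formulas of \cite[Theorem 6.1]{BBC}.

\begin{cor}\label{fourier}
Let $\mathbf A_N^{(j)}$ be tuples of $N\times N$ matrices that satisfy {\rm(A1)} and $\tr Q(\mathbf A^{(j)}_N)\to\tau_j(Q(\mathbf a^{(j)}))$ for all $Q$. Nothing is assumed about their diagonals. Theorems {\rm\ref{main}} and {\rm\ref{outliers}} remain valid if the $\Pi_j$ are replaced by either of the following:
\begin{itemize}
\item[(1)] the matrices $\Pi_jF_N\Sigma_j$, where $F_N$ is any unitary matrix with entries of modulus $N^{-1/2}$, the $\Pi_j$ are uniform signed permutations, the $\Sigma_j$ are diagonal matrices of uniform signs, and all these are independent;
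\item[(2)] independent Haar unitary matrices.
\end{itemize}
\end{cor}

Case (2), for faithful traces, recovers the theorem of \cite{CM} on unitarily invariant families, with convergence in probability. In case (1), with $F_N$ the Fourier matrix, the unitary can be applied to a vector in $O(N\log N)$ operations.

We say that homomorphisms $\phi_N$ from a group $\Gamma$ to the symmetric groups $\mathfrak S_N$ \emph{converge strongly} if, for every $y\in\C[\Gamma]$, the norm of $\phi_N(y)$ on the vectors of sum zero tends to the norm of $y$ in $C^*_r(\Gamma)$.

\begin{cor}\label{groups}
Let $\Gamma_1,\dots,\Gamma_d$ be finitely generated groups, and let $\phi_{j,N}:\Gamma_j\to\mathfrak S_N$ converge strongly. Suppose that $\phi_{j,N}(g)$ has at most $N^{o(1)}$ fixed points for each $g\ne1$. Conjugate the $\phi_{j,N}$ by independent uniform permutations. The resulting homomorphisms $\Gamma_1*\dots*\Gamma_d\to\mathfrak S_N$ converge strongly in probability.
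\end{cor}

By Remark \ref{random}, the $\phi_{j,N}$ may be random. Taking $\Gamma_j=\mathbb Z$, with the generator sent to a uniform permutation, recovers the strong convergence theorem of \cite{BoC}. The corollary also applies to free actions of finite groups, to residually finite amenable groups acting on their finite quotients, and to random actions of surface groups, whose strong convergence and fixed point counts are proved in \cite{MPH,MP}. These factors can be mixed whenever their degrees agree.

As an illustration, take the discrete torus $(\mathbb Z/\ell\mathbb Z)^k$ with $\ell$ even, and add a uniformly random perfect matching. Remove the trivial eigenvalue $2k+1$. As $\ell\to\infty$, the remaining adjacency spectrum converges in probability, in the Hausdorff metric, to the spectrum of the standard Cayley graph of $\mathbb Z^k*\mathbb Z/2\mathbb Z$.

\begin{rem}
The bound $N^{o(1)}$ in (A2) cannot be replaced by $O(\sqrt N)$. In the signed model, let $A_N^{(1)}=A_N^{(2)}$ be the projection onto $\lfloor\sqrt N\rfloor$ coordinates. The product of the two generators is zero in $\cC$, but the permuted projections share a coordinate with probability tending to $1-e^{-1}$. We do not settle the range between $N^{o(1)}$ and $\sqrt N$.
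\end{rem}

\section{Outline of the proofs}

Lemmas \ref{linear} and \ref{subord} reduce the upper bound for norms to the following inequality.

\begin{prop}\label{key}
Fix $n\ge1$, $c\in(0,1)$, and positive definite $Y_j,Z_j\in M_n(\C)$ with
\begin{equation}\label{subcrit}
\sum_{i\ne j}Y_i\le Z_j,\qquad j=1,\dots,d.
\end{equation}
Let $R_{j,N}=1+S_{j,N}$ be deterministic selfadjoint operators on $\C^n\otimes V_N$ such that $c\le R_{j,N}\le1/c$ and
$$\sum_x\bigl|(S_{j,N})_{xx}\bigr|^2+\sum_x\Bigl|\bigl((S_{j,N}Z_jS_{j,N})_{xx}-Y_j\bigr)_+\Bigr|^2\le N^{o(1)}.$$
Then, for every $\varepsilon>0$,
$$\PP\Bigl(\sum_j\Pi_jR_{j,N}^{-1}\Pi_j^*\ge d-1-\varepsilon\Bigr)\to1 .$$
\end{prop}

To prove it, we start with $d$ disjoint copies of the sites. At each step we glue together one random site from each copy, and eliminate the glued site by a Schur complement. Positivity survives as long as certain pivots of fixed size are positive. Thus we need to control only the entries of the Schur complement, and a weak bound on its norm suffices. Condition \eqref{subcrit} prevents its rows from growing. By exchangeability, the process can be stopped while a small proportion of the sites is still unglued.

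Sections \ref{gluing} and \ref{expect} carry this out. Section \ref{proofs} deduces the main results. The convergence of traces and the lower bound for norms both follow from the upper bound.

\section{The gluing process}\label{gluing}

We work under the hypotheses of Proposition \ref{key}, with $0<\varepsilon<1$. Put $u=\varepsilon/(4d)$ and $m_0=\lceil uN\rceil$. Let $R_N=\bigoplus_jR_{j,N}$ and $\iota\psi=(\Pi_j^*\psi)_j$. We want to bound from below the quadratic form
$$\fq(\psi)=\langle R_N^{-1}\iota\psi,\iota\psi\rangle-(d-1)\|\psi\|^2,\qquad\psi\in\C^n\otimes V_N.$$

At \emph{stage} $m$, for $m=N,N-1,\dots,m_0$, we have revealed the images under each $\Pi_j^*$ of the standard basis vectors with indices greater than $m$. Let $I_j$ be the set of the $m$ unused sites in the $j$th copy, and let $I$ be the disjoint union of the $I_j$. Put
$$\cV_m=\bigoplus_j\C^n\otimes V(I_j).$$
The isometries $e_x:\C^n\to\cV_m$, $x\in I$, always refer to the current sets $I_j$. The partially glued form is
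$$\fq_m(\psi,\phi)=\langle R_N^{-1}(\iota\psi+\phi),\iota\psi+\phi\rangle-(d-1)\|\psi\|^2,$$
where $\psi\in\C^n\otimes(V_N\ominus V_m)$ and $\phi\in\cV_m$. It is determined by the revealed information.

\begin{lemma}\label{sampling}
For large $N$,
$$\PP\Bigl(\min_{\|\psi\|=1}\fq(\psi)<-\varepsilon\Bigr)\le2\,\PP(\fq_{m_0}\text{ is not positive definite}).$$
\end{lemma}

\begin{proof}
Write $\psi=\psi_1+\psi_2$, where $\psi_2$ is the projection of $\psi$ on $\C^n\otimes V_{m_0}$. Then
$$\fq(\psi)=\fq_{m_0}(\psi_1,\iota\psi_2)-(d-1)\|\psi_2\|^2.$$
Replace every $\Pi_j$ by $\Pi_0\Pi_j$, where $\Pi_0$ is a further independent copy. This changes neither the joint law nor the minimum of $\fq$, and it replaces a unit minimizer $\psi$ by $\Pi_0\psi$. Conditionally on $\Pi_1,\dots,\Pi_d$, the mean of $\|(\Pi_0\psi)_2\|^2$ is at most $m_0/N\le2u$. With conditional probability at least $1/2$ we therefore have $(d-1)\|(\Pi_0\psi)_2\|^2\le\varepsilon$. If the minimum is less than $-\varepsilon$, the new form $\fq_{m_0}$ then takes a negative value.
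\end{proof}

When $\fq_m$ is positive definite, define a positive operator $R_m$ on $\cV_m$ by
$$\langle R_m^{-1}\phi,\phi\rangle=\min_\psi\fq_m(\psi,\phi).$$
Taking $\psi=0$ shows that $R_m\ge c$. We write $S=R_m-1$, and use primes for objects at stage $m-1$.

The next step selects independent uniform sites $x_j\in I_j$ and, in the signed model, independent signs. It defines an isometry
$$E=(E_1,\dots,E_d):\C^{nd}\to\cV_m,$$
where $E_j=\pm e_{x_j}$ in the signed model and $E_j=e_{x_j}$ in the unsigned one. In both models, \emph{the $E_j$ are independent and have mean zero}, conditionally on the past. By \eqref{frame}, $\cV_{m-1}$ is the orthogonal complement of the range of $E$.

Let $J:\C^n\to\C^{nd}$ be the map $v\mapsto(v,\dots,v)$, and put
$$K=JJ^*-1,\qquad T=E^*SE,\qquad p=J^*(1+T)^{-1}J-(d-1).$$
The matrix $K$ has zero diagonal blocks and identity off-diagonal blocks, and $K^{-1}=JJ^*/(d-1)-1$.

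\begin{lemma}\label{step}
If $\fq_m$ is positive definite and $p>0$, then $\fq_{m-1}$ is positive definite. In this case $M=(K^{-1}-T)^{-1}$ exists, $\|M\|\le C(1+\|p^{-1}\|)$ with $C=C(c,d)$, and $S'$ is the compression to $\cV_{m-1}$ of
$$\widetilde S=S+\Delta,\qquad\Delta=SEME^*S.$$
\end{lemma}

\begin{proof}
After minimizing over the variables glued earlier, $\fq_{m-1}$ becomes
\begin{equation}\label{reduced}
\langle R_m^{-1}(EJv+\phi),EJv+\phi\rangle-(d-1)\|v\|^2,\qquad v\in\C^n,\ \phi\in\cV_{m-1}.
\end{equation}
Its minimum over $\phi$ is $\langle pv,v\rangle$, because $E^*R_mE=1+T$. This proves the first assertion. With $\Gamma=1+T\ge c$, the Woodbury identity gives
$$M=-\Gamma^{-1}+\Gamma^{-1}Jp^{-1}J^*\Gamma^{-1},$$
and hence the bound on $M$.

Given $\xi\in\cV_{m-1}$, the vector $\phi=R_{m-1}\xi$ is found by minimizing \eqref{reduced} minus $2\Re\langle\phi,\xi\rangle$. The equations for the minimizer say that, for some $y\in\C^{nd}$,
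$$EJv+\phi=R_m(\xi+Ey),\qquad J^*y=(d-1)v.$$
Applying $E^*$ gives $y=ME^*S\xi$. Projecting on $\cV_{m-1}$ then gives the formula for $S'$.
\end{proof}

Let $Z=\bigoplus_jZ_j\otimes1$ on $\cV_m$, and put $W=SZS$. For $x\in I_j$ set $Y_x=Y_j$ and
$$\delta_x=|S_{xx}|,\qquad\beta_x=|(W_{xx}-Y_x)_+|.$$
We follow three quantities:
$$D_0=N+\Tr S^4,\qquad D_1=\sum_{x\in I}\delta_x^2,\qquad D_2=\sum_{x\in I}\beta_x^2.$$
Choose $\Lambda=N^{o(1)}$, tending to infinity, such that $D_1,D_2\le\Lambda$ at stage $N$. Fix a large constant $L$. A stage is \emph{controlled} if $\fq_m$ is positive definite and
\begin{equation}\label{control}
D_0\le LN,\qquad D_1\le\Lambda^2,\qquad D_2\le\Lambda^5.
\end{equation}

From now on, constants $C$ depend only on $n,d,c,u$ and the matrices $Y_j,Z_j$. Constants $C_L$ may also depend on $L$, and $N$ is large in terms of $L$. Until the end of the proof of Lemma \ref{drift}, we condition on a controlled stage $m>m_0$.

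Define
$$\alpha_x=|Se_x|^2,\qquad b_x=1+|S^2e_x|^2+|We_x|^2 .$$
Since $Z$ is bounded above and below, \eqref{frame} and H\"older's inequality give
\begin{equation}\label{rows}
\alpha_x\le C(1+\beta_x),\qquad\alpha_x\le Cb_x,\qquad\sum_xb_x\le CD_0 .
\end{equation}
By \eqref{control} and the bound $b_x\le1+C\|S\|^2\alpha_x$,
\begin{equation}\label{crude}
\delta_x,\ \beta_x,\ \alpha_x\le N^{o(1)},\qquad\|S\|\le N^{1/4+o(1)},\qquad b_x\le N^{1/2+o(1)}.
\end{equation}
For selfadjoint $B$ and $z\in I$, we use repeatedly that
\begin{equation}\label{average}
\sum_{x\in I}|B_{xz}|^2\le2|Be_z|^2,\qquad\EE|B_{x_iz}|^2\le\frac CN|Be_z|^2 .
\end{equation}

Write $\delta_i=\delta_{x_i}$, $\beta_i=\beta_{x_i}$ and $\gamma_i=\delta_i+\beta_i$. Put
$$h=1+\sum_i\gamma_i,\qquad b=\sum_ib_{x_i},$$
$$\rho=\sum_{i<l}\bigl(\gamma_i\gamma_l+|S_{x_ix_l}|\bigr),\qquad\rho'=\sum_{i<l}|W_{x_ix_l}|.$$
Then $\|T\|\le Ch$, $|SE|^2\le Ch$, $\rho\le Ch^2$ and $h\le C\Lambda^{5/2}$.

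Call the step \emph{good} if at most one of the blocks $T_{il}$, $i\le l$, has $|T_{il}|>\Lambda^{-3}$, and \emph{bad} otherwise. In a sparse model, a good step is allowed to close a short cycle.

\begin{lemma}\label{good}
The step is bad with probability at most $N^{-2+o(1)}$. On a good step, $p>0$ and $\|M\|\le Ch$. Moreover, if $T^\circ$ is the block diagonal part of $T$, then
\begin{equation}\label{expandM}
\|M-K-KT^\circ K\|\le Ch^2\rho .
\end{equation}
\end{lemma}

\begin{proof}
Every block satisfies $\EE|T_{il}|^2\le N^{-1+o(1)}$. For $i\ne l$, this bound already holds after averaging over either one of $x_i,x_l$, by \eqref{crude} and \eqref{average}. Consider two distinct blocks. Either both are diagonal, and hence independent, or one of them is off-diagonal and involves a site that the other does not. The product of their squared norms thus has mean at most $N^{-2+o(1)}$. Markov's inequality proves the first assertion.

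On a good step, let $T_0$ keep only the largest block of $T$ and its adjoint. Then $\|T-T_0\|\le C\Lambda^{-3}$ and $1+T_0\ge c/2$. Let $p_0$ be defined like $p$, with $T_0$ in place of $T$, so that $\|p-p_0\|\le C\Lambda^{-3}$.

If the block is $T_{ii}$, then $p_0=(1+T_{ii})^{-1}\ge1/h$. If it is off-diagonal, the spectrum of $T_0$ is symmetric, so $1+T_0\le2-c/2$. Then
$$p_0\ge(d-2)+\frac2{2-c/2}-(d-1)\ge\frac c4.$$
Since $h\Lambda^{-3}\to0$, in both cases $p\ge1/(Ch)$. Lemma \ref{step} gives $\|M\|\le Ch$.

Finally, $M=K+KTK+K(TKT)M$. We have $\|T-T^\circ\|\le C\rho$. Since $K$ has zero diagonal blocks, $\|T^\circ KT^\circ\|\le C\rho$, and hence $\|TKT\|\le Ch\rho$. This proves \eqref{expandM}.
\end{proof}

\section{Expectations along the gluing process}\label{expect}

Call a site \emph{tame} if $\delta_x+\beta_x\le1$, and \emph{wild} otherwise. Tame sites have $\alpha_x\le C$. By \eqref{control}, there are at most $N^{o(1)}$ wild sites.

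\begin{lemma}\label{moments}
For each $k$,
\begin{equation}\label{conditional}
\EE(\rho^2\mid x_k)\le N^{-1+o(1)},\qquad\EE(\rho'^2\mid x_k)\le N^{-1/2+o(1)}.
\end{equation}
Moreover,
\begin{equation}\label{weighted}
\EE\,h^{12}b\le\frac{CD_0}N,\qquad\EE\,h^{12}b\rho^2\le\frac{C_L}N,\qquad\EE\,h^{12}\rho'^2\le\frac{C_L}N.
\end{equation}
\end{lemma}

\begin{proof}
Each term of $\rho$ and $\rho'$ involves a site other than $x_k$. Averaging over that site gives \eqref{conditional}, by \eqref{control}, \eqref{crude} and \eqref{average}.

The event that a given $x_k$ is wild has probability at most $N^{-1+o(1)}$. By \eqref{crude} and \eqref{conditional}, it contributes at most $N^{-1/2+o(1)}$ to the first expectation in \eqref{weighted}, and at most $N^{-3/2+o(1)}$ to each of the other two.

If all the chosen sites are tame, then $h\le C$. The first and third bounds follow from $\EE b\le CD_0/N$ and $\EE\rho'^2\le CD_0/N^2$. For the second, note that $\EE\,b\gamma_i^2\gamma_l^2\le N^{-3/2+o(1)}$ when $i\ne l$. In a term $b_{x_k}|S_{x_ix_l}|^2$ we may assume that $l\ne k$. Averaging over $x_l$ then gives at most $Cb_{x_k}\alpha_{x_i}/N$, which is at most $Cb_{x_k}/N$ when $x_i$ is tame.
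\end{proof}

After a bad step we set $D_0'=D_1'=D_2'=0$.

\begin{lemma}\label{drift}
At a controlled stage,
\begin{align}
\EE D_0'&\le(1+C/N)D_0,\label{d0}\\
\EE D_1'&\le(1+C_L/N)D_1+C_L/N,\label{d1}\\
\EE D_2'&\le(1+C_L/N)D_2+C_L(1+D_1^2)/N.\label{d2}
\end{align}
\end{lemma}

\begin{proof}
\emph{Proof of \eqref{d0}.} On a bad step, define $\Delta$ with $M=K$. Compression decreases Schatten norms, so $D_0'\le N+\Tr(S+\Delta)^4$ on every step. Expanding the fourth power,
$$D_0'\le D_0+4\Tr(S^3\Delta)+C|S\Delta|^2+C|\Delta^2|^2 .$$
Here $|\Delta|\le Ch^2$ and $|S\Delta|^2\le Ch^3b$. By \eqref{weighted}, the last two terms have mean at most $CD_0/N$.

Next, $\Tr(S^3\Delta)=\Tr(ME^*S^5E)$. The same expression with $K$ in place of $M$ has mean zero, because $K$ has zero diagonal blocks and the $E_j$ are independent and centered. We estimate the difference by \eqref{expandM}, using
$$|(S^5)_{x_ix_l}|\le\|S\|\,(b_{x_i}b_{x_l})^{1/2}.$$
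The $(i,l)$ block of $KT^\circ K$ is $\sum_{k\ne i,l}T_{kk}$, which is independent of $x_i$ and $x_l$. It contributes at most $C_L\|S\|(D_1/N)^{1/2}$. The remainder in \eqref{expandM} contributes at most $C\|S\|\,\EE\,h^2\rho b\le C_L\|S\|N^{-1/2}$, by Cauchy--Schwarz and \eqref{weighted}. Both bounds tend to zero. Since $D_0\ge N$, this proves \eqref{d0}.

\smallskip
\emph{The change at one site.} Suppose that the step is good, and let
$$\widetilde W=\widetilde S(1-EE^*)Z\widetilde S.$$
Since $Z$ commutes with $EE^*$, the operator $W'$ is the compression of $\widetilde W$. Fix $z\in I$ and put
$$r=E^*Se_z,\qquad w=E^*We_z,\qquad y=Mr,\qquad v=Ty.$$
Each of these is a column of $d$ blocks of size $n$, and $y=K(r+v)$. Write
$$f_i=|r_i|,\quad g_i=|r_i|+|w_i|,\quad f=\sum_if_i,\quad g=\sum_ig_i,$$
and $\hat f_k=f-f_k$, $\hat g_k=g-g_k$. Note that $\hat f_k$ and $\hat g_k$ are independent of $x_k$.

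We have $|y|\le Chf$ and $|v_i|\le\delta_i|y_i|+C\rho|y|$. Since $y_k=\sum_{i\ne k}(r_i+v_i)$,
$$|y_k|\le\hat f_k+Chf\Bigl(\rho+\sum_{i\ne k}\gamma_i\Bigr).$$
The product of $\gamma_k$ with the last parenthesis is at most $2h\rho$. Therefore
\begin{equation}\label{response}
|v_k|\le\delta_k\hat f_k+Ch^2\rho f,\qquad\beta_k|y_k|^2\le2\beta_k\hat f_k^2+Ch^5\rho f^2 .
\end{equation}

Let $\mathbf Y$ and $\mathbf Z$ be the block diagonal matrices with blocks $Y_i$ and $Z_i$. From $\widetilde Se_z=Se_z+SEy$ and $E^*\widetilde Se_z=r+v$ we obtain
\begin{align*}
\widetilde S_{zz}-S_{zz}&=r^*Kr+(Kr)^*v,\\
\widetilde W_{zz}-W_{zz}&=2\Re(w^*y)+y^*(E^*WE)y-(r+v)^*\mathbf Z(r+v).
\end{align*}
Now $E^*WE\le\mathbf Y+\operatorname{diag}(\beta_1,\dots,\beta_d)+C\rho'$. The diagonal blocks of $K\mathbf YK-\mathbf Z$ are $\sum_{i\ne k}Y_i-Z_k$, and they are nonpositive by \eqref{subcrit}. Hence $K\mathbf YK-\mathbf Z\le\Xi$, where $\Xi$ is a fixed matrix with zero diagonal blocks. Define
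$$\xi_1=r^*Kr,\qquad\xi_2=2\Re(w^*Kr)+r^*\Xi r .$$
Substituting $y=K(r+v)$, we find that $\widetilde W_{zz}-W_{zz}-\xi_2$ is bounded above by the scalar
$$C\Bigl(\sum_k\hat g_k|v_k|+f|v|+|v|^2+\sum_k\beta_k|y_k|^2+\rho'|y|^2\Bigr).$$
By \eqref{response}, it follows that
\begin{equation}\label{increment}
|\widetilde S_{zz}-S_{zz}-\xi_1|\le f\eta_1,\qquad\widetilde W_{zz}-W_{zz}\le\xi_2+f\eta_2,
\end{equation}
where
\begin{align*}
\eta_1&=C\sum_k\delta_k\hat g_k+Ch^6\rho g,\\
\eta_2&=C\sum_k(\delta_k+\delta_k^2+\beta_k)\hat g_k+Ch^6(\rho g+\rho'f).
\end{align*}

\smallskip
\emph{Summation over the sites.} The quantities $\xi_s$ and $\eta_s$, for $s=1,2$, are defined on all steps, and depend on $z$. Each term of $\xi_s$ is bilinear in two different $E_i$. Hence $\EE\xi_s=0$ and $\EE|\xi_s|^2\le C\alpha_zb_z/N^2$. Separating tame and wild sites, we get
\begin{equation}\label{xi}
\sum_z\EE|\xi_s|^2\le\frac C{N^2}\bigl(D_0+N^{1/2+o(1)}\bigr)\le\frac{C_L}N.
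\end{equation}
For each $z$, independence and \eqref{crude}, \eqref{average}, \eqref{conditional} give
\begin{equation}\label{etaone}
\EE\eta_s^2\le N^{-3/2+o(1)}.
\end{equation}
On the other hand, $\sum_zg_i^2\le Cb_{x_i}$ and $\sum_zf^2\le Ch$. By independence and Lemma \ref{moments},
\begin{equation}\label{etaall}
\sum_z\EE\eta_1^2\le\frac{C_L}N(1+D_1),\qquad\sum_z\EE\eta_2^2\le\frac{C_L}N(1+D_1^2+D_2).
\end{equation}
Here we used $h\rho'^2h^{12}\le Ch^{12}\rho'^2$ when all chosen sites are tame; the wild contribution is $N^{-3/2+o(1)}$, as in that lemma.

Let $\widetilde D_1,\widetilde D_2$ be defined like $D_1,D_2$, using $\widetilde S,\widetilde W$ and the old vectors $e_z$, $z\in I$. Set them equal to zero on a bad step. Put $B_1=S_{zz}$ and $B_2=(W_{zz}-Y_z)_+$. The function $B\mapsto|B_+|$ is monotone. So by \eqref{increment}, the term of $\widetilde D_s$ with index $z$ is at most
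\begin{equation}\label{square}
|B_s+\xi_s|^2+|\xi_s|^2+C|B_s|f\eta_s+Cf^2\eta_s^2 .
\end{equation}
This bound holds trivially on bad steps as well. The first term has mean $|B_s|^2+\EE|\xi_s|^2$.

If $z$ is tame, then $f\le C$ and $\EE f^2\le C/N$. The last two terms of \eqref{square} then have mean at most $C|B_s|^2/N+C\EE\eta_s^2$. If $z$ is wild, then $f\le N^{o(1)}$ and $\EE f^2\le N^{-1+o(1)}$, and by \eqref{etaone} these two terms have mean at most $N^{-5/4+o(1)}$. There are at most $N^{o(1)}$ wild sites. Summing and using \eqref{xi} and \eqref{etaall}, we obtain \eqref{d1} and \eqref{d2} with $\widetilde D_s$ in place of $D_s'$.

\smallskip
\emph{The change of the vectors $e_z$.} In the signed model, $D_s'\le\widetilde D_s$ and we are done. In the unsigned model, \eqref{newframe} and \eqref{average} show that, for selfadjoint $B$,
$$\sum_{z\in I'}|e_z'^*Be_z'-B_{zz}|^2\le\frac C{N^2}|BE|^2+\frac C{N^4}|B|^2 .$$
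We apply this on a good step to $B=\widetilde S$ and $B=\widetilde W$. In both cases $|B|^2\le N^{1+o(1)}$. The identity $\widetilde SE=SE(1+MT)$ and the bounds on $M,T,SE$ and $\Delta$ give $|BE|^2\le Ch^{12}b$. The function $B\mapsto|B_+|$ is $1$-Lipschitz, and $(x+y)^2\le(1+1/N)x^2+(1+N)y^2$. Consequently
$$D_s'\le(1+1/N)\widetilde D_s+Ch^{12}b/N+N^{-2+o(1)}.$$
Taking expectations and using \eqref{weighted} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition {\rm\ref{key}}]
At stage $N$ we have $D_0\le CN$ and $D_1,D_2\le\Lambda$, so this stage is controlled if $L$ is large. Run the process until stage $m_0$. Freeze it after the first bad step, or at the first stage where \eqref{control} fails. By Lemmas \ref{step} and \ref{good}, the forms $\fq_m$ remain positive definite as long as the steps are good.

There are at most $N$ steps, and $D_1^2\le\Lambda^4$ at controlled stages. Iterating Lemma \ref{drift}, we find that the final values satisfy
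$$\EE D_0\le CN,\qquad\EE D_1\le C_L\Lambda,\qquad\EE D_2\le C_L\Lambda^4 .$$
By Markov's inequality and Lemma \ref{good}, the probability that the process is frozen is at most
$$C/L+C_L/\Lambda+N^{-1+o(1)}.$$
Let $N\to\infty$ and then $L\to\infty$. We conclude that $\fq_{m_0}$ is positive definite with probability tending to one. The proposition follows from Lemma \ref{sampling}.
\end{proof}

\section{The permutation invariant models}\label{proofs}

\begin{proof}[Proof of Theorem {\rm\ref{main}}]
\emph{Step 1: sums.} Let $X_j$ be the value at $\mathbf a^{(j)}$ of a selfadjoint $n\times n$ matrix of polynomials, and let $X_{j,N}$ be its value at $\mathbf A_N^{(j)}$. Suppose that $\sum_jX_j<0$ in $M_n(\cC)$. We claim that
\begin{equation}\label{sum}
\Bigl\|\Bigl(\sum_j\Pi_jX_{j,N}\Pi_j^*\Bigr)_+\Bigr\|\to0\quad\text{in probability.}
\end{equation}

Take $\omega_j,G,Z_j,S_j$ from Lemma \ref{subord}. By (A1), evaluation at $\mathbf A_N^{(j)}$ defines an isometric $*$-homomorphism from $\cA_j$ into
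$$\cQ=\prod_NB(V_N)\Big/\bigoplus_NB(V_N).$$
In particular, $\omega_j-X_{j,N}$ is bounded above and below by positive constants for large $N$. The same is true of
$$R_{j,N}=1+S_{j,N}=G^{-1/2}(\omega_j-X_{j,N})^{-1}G^{-1/2}.$$
By Lemma \ref{subord},
\begin{equation}\label{identity}
\sum_j\Pi_jR_{j,N}^{-1}\Pi_j^*=d-1-G^{1/2}\Bigl(\sum_j\Pi_jX_{j,N}\Pi_j^*\Bigr)G^{1/2}.
\end{equation}

Fix a small $\varepsilon>0$. Approximate the inverse uniformly by polynomials and apply (A2). We find that all but $N^{o(1)}$ sites belong to the set $\mathcal G_j$ on which
$$|(S_{j,N})_{xx}|\le\varepsilon,\qquad(S_{j,N}Z_jS_{j,N})_{xx}\le\tau_j(S_jZ_jS_j)+\varepsilon .$$
Define
$$\widehat S_{j,N}=S_{j,N}-\sum_{x\in\mathcal G_j}e_x(S_{j,N})_{xx}e_x^*,\qquad Y_j=\tau_j(S_jZ_jS_j)+G/d .$$
Then \eqref{subcrit} holds, and $\|\widehat S_{j,N}-S_{j,N}\|\le2\varepsilon$. For $x\in\mathcal G_j$ we have $(\widehat S_{j,N})_{xx}=O(1/N)$. If $\varepsilon$ is small enough, we also have $(\widehat S_{j,N}Z_j\widehat S_{j,N})_{xx}\le Y_j$ for these sites. At the remaining sites, both matrices are bounded.

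Proposition \ref{key} thus applies to $1+\widehat S_{j,N}$. With probability tending to one, the left side of \eqref{identity} is at least $d-1-C\varepsilon$, where $C$ does not depend on $\varepsilon$. This proves \eqref{sum}.

\smallskip
\emph{Step 2: the upper bound.} Every subsequence has a further subsequence along which \eqref{sum} holds almost surely for all $n$ and all such matrices of polynomials with rational complex coefficients. Fix a sample point in this event, and form $\cQ$ along the subsequence. Let $\Psi_j:\cA_j\to\cQ$ send $\mathbf a^{(j)}$ to the class of $\Pi_j\mathbf A_N^{(j)}\Pi_j^*$. By approximation, the hypothesis of Lemma \ref{linear} holds. We obtain a $*$-homomorphism $\Psi:\cC\to\cQ$ that sends $P(\mathbf a)$ to the class of $(P_N)$. It follows that
\begin{equation}\label{upper}
\bigl(\|P_N\|-\|P(\mathbf a)\|_\cC\bigr)_+\to0\quad\text{in probability.}
\end{equation}

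\smallskip
\emph{Step 3: traces.} It suffices to show that $\tr w_N\to0$ in probability for every reduced word $w$ whose letters are polynomials. For a single letter this follows from (A2) and \eqref{frame}.

Otherwise, choose any sites $x_N$ and adjoin the projection $e_{x_N}e_{x_N}^*$ to the first tuple. Any subsequence has a further subsequence along which the norms and traces of all polynomials in the enlarged tuple converge. This defines a larger algebra $\cA_1$ with a trace, containing a projection $q$, for which (A1) holds.

A monomial $B$ containing the new projection has bounded norm and rank at most one, so $\sum_x|B_{xx}|$ is bounded. Hence (A2) holds as well, and $q\in\cI_1$. By Lemma \ref{compress}, $qwq=0$ in the enlarged free product. Applying \eqref{upper} to the enlarged tuples gives
$$\langle w_N\Pi_1e_{x_N},\Pi_1e_{x_N}\rangle\to0\quad\text{in probability.}$$
These variables are bounded, and the sites and the subsequence were arbitrary. Therefore
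$$\EE|\tr w_N|\le\max_x\EE|\langle w_N\Pi_1e_x,\Pi_1e_x\rangle|\to0 .$$

\smallskip
\emph{Step 4: the lower bound.} Refine the subsequence in Step 2 so that the traces of all polynomials converge almost surely. Then $|\tau(y)|\le\|\Psi(y)\|$ for $y\in\cC$. Thus $\tau$ vanishes on the ideal $\ker\Psi$. Since $\Omega$ is cyclic, $\lambda$ vanishes on this ideal too.

Let $y\in\ker\Psi$ and $b,b'\in\cI_j$. By Lemma \ref{compress}, $b\Phi_j(y)b'=byb'$ belongs to $\ker\Psi\cap\cA_j$, which is zero by (A1). By nondegeneracy, the compression of $\Ind\pi_j^0(y)$ to $\Omega\otimes\cK_j^0$ vanishes. This holds for every $y$ in an ideal, and the subspace is cyclic. Hence $\Ind\pi_j^0$ vanishes on $\ker\Psi$.

We have shown that $\ker\Psi=0$. So $\Psi$ is isometric, which means that $\limsup\|P_N\|=\|P(\mathbf a)\|_\cC$ along our subsequence. The same argument applies to each of its subsequences, and the upper limit is therefore a limit. Convergence in probability follows.
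\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{outliers}}]
Take $\pi_j^0$ to be the direct sum of the evaluations at the points of $\Theta_j$. The spectrum of $P(\mathbf a)$ in $\cC$ is then the set in (1). Part (1) follows by applying Theorem \ref{main} to all polynomials in $P$.

For $s\in\supp\mu_j$, define $a^{j,s}$ by inducing the evaluation at $s$. The representation $\lambda\cong\Ind\lambda_j$ is the direct integral of these representations with respect to $\mu_j$, and $a^{j,s}$ is norm continuous in $s$. Hence $\sigma(P(a^{j,s}))\subset\sigma(P(a))$. The operator $P(a^{j,\theta})-P(a^{j,s})$ has finite rank. By Weyl's theorem, the spectrum of $P(a^{j,\theta})$ outside $\sigma(P(a))$ consists of isolated eigenvalues of finite multiplicity.

Choose $\varepsilon$ so that $[t-2\varepsilon,t+2\varepsilon]$ contains no point of the spectrum of $P(\mathbf a)$ other than possibly $t$. The spectral projection of $P(\mathbf a)$ at $t$ is $f=\bigoplus f_{j,\theta}\in\cC$. The projection $q_{j,\theta}=1_{\{\theta\}}\in\cA_j$ acts as $p_\Omega$ in the summand $(j,\theta)$ and as zero in all other summands. By cyclicity, $\cC$ contains all compact operators on that summand. Consequently $f$ is Murray--von Neumann equivalent, in a matrix algebra over $\cC$, to a direct sum containing $\rank f_{j,\theta}$ copies of each $q_{j,\theta}$. Also,
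$$q_{j,\theta}fq_{j,\theta}=\|f_{j,\theta}\Omega\|^2q_{j,\theta}.$$

Now apply the homomorphism $\Psi$ from the preceding proof, along a subsequence on which it exists almost surely. The element $\Psi(f)$ is represented by $(f_N)$, and $\Psi(q_{j,\theta})$ by the spectral projections $(q_N)$, of rank $k_{j,\theta}$. Projections that represent equivalent elements over $\cQ$ have the same rank for large $N$. This proves (2), and the displayed identity proves (3).
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{fourier}}]
Let $B=Q(\mathbf A_N^{(j)})$. Each diagonal entry of $F_N\Sigma_jB\Sigma_jF_N^*$ has mean $\tr B$ and variance at most
$$\frac2{N^2}\sum_{x\ne z}|B_{xz}|^2\le\frac{2\|B\|^2}N.$$
By Chebyshev's inequality, the expected number of exceptional sites in (A2) is bounded. Remark \ref{random} gives case (1).

For a Haar unitary $U_j$, the diagonal entries of $U_jBU_j^*$ have the same mean and variance at most $\|B\|^2/N$. Since $\Pi_jU_j$ is again Haar distributed, case (2) follows in the same way.
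\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{groups}}]
Use the unsigned model with $\cA_j=C^*_r(\Gamma_j)$ and its canonical faithful trace. Condition (A1) is the assumed strong convergence. If $x$ is not fixed by $\phi_{j,N}(g)$, then $\phi_{j,N}(g)_{xx}=-1/(N-1)$, so (A2) holds. Finally, $\cC=C^*_r(\Gamma_1*\dots*\Gamma_d)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} G. W. Anderson and B. Farrell, \emph{Asymptotically liberating sequences of random unitary matrices}, Adv. Math. \textbf{255} (2014), 381--413.

\bibitem{ACDGM} B. Au, G. C\'ebron, A. Dahlqvist, F. Gabriel and C. Male, \emph{Freeness over the diagonal for large random matrices}, Ann. Probab. \textbf{49} (2021), 157--179.

\bibitem{BSS} J. Batson, D. A. Spielman and N. Srivastava, \emph{Twice-Ramanujan sparsifiers}, SIAM J. Comput. \textbf{41} (2012), 1704--1721.

\bibitem{BBC} S. T. Belinschi, H. Bercovici and M. Capitaine, \emph{On the outlying eigenvalues of a polynomial in large independent random matrices}, arXiv:1703.08102.

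\bibitem{BC} S. T. Belinschi and M. Capitaine, \emph{Spectral properties of polynomials in independent Wigner and deterministic matrices}, J. Funct. Anal. \textbf{273} (2017), 3901--3963.

\bibitem{BoC} C. Bordenave and B. Collins, \emph{Eigenvalues of random lifts and polynomials of random permutation matrices}, Ann. of Math. (2) \textbf{190} (2019), 811--875.

\bibitem{BQZ} C. Bordenave, Y. Qiu and Y. Zhang, \emph{Spectral gap of sparse bistochastic matrices with exchangeable rows}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{56} (2020), 2971--2995.

\bibitem{CDG} G. C\'ebron, A. Dahlqvist and F. Gabriel, \emph{Freeness of type B and conditional freeness for random matrices}, arXiv:2205.01926.

\bibitem{CGTV} C.-F. Chen, J. Garza-Vargas, J. A. Tropp and R. van Handel, \emph{A new approach to strong convergence}, arXiv:2405.16026.

\bibitem{CM} B. Collins and C. Male, \emph{The strong asymptotic freeness of Haar and deterministic matrices}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{47} (2014), 147--163.

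\bibitem{F} J. Friedman, \emph{A proof of Alon's second eigenvalue conjecture and related problems}, Mem. Amer. Math. Soc. \textbf{195} (2008), no. 910.

\bibitem{HT} U. Haagerup and S. Thorbj{\o}rnsen, \emph{A new application of random matrices: ${\rm Ext}(C^*_{\rm red}(F_2))$ is not a group}, Ann. of Math. (2) \textbf{162} (2005), 711--775.

\bibitem{Le} F. Lehner, \emph{Computing norms of free operators with matrix coefficients}, Amer. J. Math. \textbf{121} (1999), 453--486.

\bibitem{Mag} M. Magee, \emph{Strong convergence of unitary and permutation representations of groups}, arXiv:2503.21619.

\bibitem{MP} M. Magee and D. Puder, \emph{The asymptotic statistics of random covering surfaces}, Forum Math. Pi \textbf{11} (2023), e15.

\bibitem{MPH} M. Magee, D. Puder and R. van Handel, \emph{Strong convergence of uniformly random permutation representations of surface groups}, arXiv:2504.08988.

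\bibitem{M} C. Male, \emph{The norm of polynomials in large random and deterministic matrices}, Probab. Theory Related Fields \textbf{154} (2012), 477--532.

\bibitem{Ni} A. Nica, \emph{Asymptotically free families of random unitaries in symmetric groups}, Pacific J. Math. \textbf{157} (1993), 295--310.

\bibitem{Pa} V. Paulsen, \emph{Completely bounded maps and operator algebras}, Cambridge University Press, 2002.

\bibitem{Pi} G. Pisier, \emph{A simple proof of a theorem of Kirchberg and related results on $C^*$-norms}, J. Operator Theory \textbf{35} (1996), 317--335.

\bibitem{Sh} D. Shlyakhtenko, \emph{Free probability of type B and asymptotics of finite rank perturbations of random matrices}, Indiana Univ. Math. J. \textbf{67} (2018), 971--991.

\bibitem{SW} P. von Soosten and S. Warzel, \emph{Random characteristics for Wigner matrices}, Electron. Commun. Probab. \textbf{24} (2019).

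\bibitem{V91} D. Voiculescu, \emph{Limit laws for random matrices and free products}, Invent. Math. \textbf{104} (1991), 201--220.

\bibitem{V00} D. Voiculescu, \emph{The coalgebra of the free difference quotient and free probability}, Internat. Math. Res. Notices (2000), no. 2, 79--106.

\bibitem{VDN} D. Voiculescu, K. Dykema and A. Nica, \emph{Free random variables}, CRM Monograph Series 1, Amer. Math. Soc., 1992.

\end{thebibliography}
\end{document}
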